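\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmh}{\mathrm{h}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmM}{\mathrm{M}}
\newcommand{\rmN}{\mathrm{N}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
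\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\baselineskip=14pt

\begin{center}
{\Large\bf Linear forms in $p$--adic logarithms, uniformly in $p$:\\[2pt]
fewnomials, cyclotomic forms and the $abc$ problem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\noindent{\bf Abstract.}
Let $\alpha_1,\dots,\alpha_n$ be nonzero elements of a number field, with logarithmic heights bounded by $h_1,\dots,h_n\geqslant1$, and let $b_1,\dots,b_n$ be integers bounded by $B\geqslant 3$. We prove that if $\alpha_1^{b_1}\cdots\alpha_n^{b_n}-1$ is not zero, then its order at a prime ideal above $p$ is at most
\[
C^n\,h_1\cdots h_n\,(\log B)\,\log\min\{B,p\},
\]
where $C$ depends only on the field. The classical estimates grow almost linearly with $p$. It follows that the nontrivial primitive values of a binary fewnomial with fixed coefficients and large degree $d$ have radical at least $\exp(d^{1-o(1)})$, that $\ord_p(2^{p-1}-1)\ll(\log p)^2$, and that $2^n-1$ has a prime factor $\gg\varphi(n)^2/(\log n)^2$. We also obtain $\log\log c\ll\sqrt{\log R\,\log\log R}$ for all coprime triples $a+b=c>2$ with radical $R$.

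\section{Introduction}

Fouvry and Waldschmidt \cite{FW} have counted the integers which are values of a family of binary fewnomials
\begin{equation}\label{eq:F}
F(X,Y)=a_0X^{kr}+a_1X^{k(r-1)}Y^k+\cdots+a_rY^{kr},
\end{equation}
where $r$ is fixed and $k$ grows. Their Diophantine ingredient is a lower bound for a linear form in two logarithms, which shows that the nonzero values of these forms are large. They announce that the $abc$ conjecture leads much further.

That conjecture concerns more than the size of the values: it predicts that their radicals are large as well. Linear forms in logarithms have said little on this question, because the known bounds for the exponent of a prime $p$ in $\alpha_1^{b_1}\cdots\alpha_n^{b_n}-1$ contain a factor which is nearly $p$. The same factor limits what is known about Fermat quotients, about the prime factors of $2^n-1$, and about the $abc$ conjecture itself.

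We prove a bound which is uniform in $p$ (Theorem \ref{th:main}). We then apply it to the fewnomials \eqref{eq:F}, to cyclotomic forms, where it gives a conjecture of Stewart up to a factor $(\log n)^2$, and to the $abc$ problem (Theorems \ref{th:few}, \ref{th:cyc} and \ref{th:abc}). All these results are unconditional.

\subsection{About heights and valuations}

Let $K$ be a number field of degree $D$, let $\calO_K$ be its ring of integers and let $\Delta_K$ be the absolute value of its discriminant. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends one of the usual absolute values of $\Q$, and $D_v$ is the local degree. For $\alpha\in K^\times$, the product formula and the absolute logarithmic height read
\[
\sum_v\frac{D_v}{D}\log|\alpha|_v=0,\qquad
\rmh(\alpha)=\sum_v\frac{D_v}{D}\log\max\{1,|\alpha|_v\}.
\]
Let $\gp$ be a nonzero prime ideal of $\calO_K$, of norm $\rmN\gp$, lying above the prime number $p$. The exponent of $\gp$ in $\alpha$ is denoted by $\ord_\gp\alpha$. The term attached to $\gp$ in the product formula is $-(\ord_\gp\alpha)(\log \rmN\gp)/D$, so that
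\begin{equation}\label{eq:Liouville}
|\ord_\gp\alpha|\,\log \rmN\gp\leqslant D\,\rmh(\alpha).
\end{equation}
For a nonzero rational integer $a$, we write $\rad(a)$ for the product of the primes dividing $a$ and $P(a)$ for the largest of them, with $P(\pm1)=1$.

\subsection{About linear forms in $p$--adic logarithms}

Let $\alpha_1,\dots,\alpha_n\in K^\times$, $b_1,\dots,b_n\in\Z$ and $h_1,\dots,h_n\in\R$ satisfy
\begin{equation}\label{eq:z}
z:=\alpha_1^{b_1}\cdots\alpha_n^{b_n}\neq1,\qquad
h_j\geqslant\max\{1,D\,\rmh(\alpha_j)\}\quad(1\leqslant j\leqslant n).
\end{equation}
For $B\geqslant\max\{3,|b_1|,\dots,|b_n|\}$, the theorem of Yu \cite{Y1} gives
\begin{equation}\label{eq:Yu}
\ord_\gp(z-1)\leqslant C(D)^n\,\frac{\rmN\gp}{(\log \rmN\gp)^2}\,h_1\cdots h_n\log B .
\end{equation}
The factor $\rmN\gp$ appears because the method begins by passing to elements congruent to $1$ modulo $\gp$. As a result, \eqref{eq:Yu} is weaker than Liouville's inequality as soon as $p$ is a little larger than $B$. Over $\Q$, Stewart \cite{S2}, using \cite{Y2}, gained a factor $\exp(c\log p/\log\log p)$ with $c>0$.

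For the $abc$ problem, a way around this factor was recently proposed by Zhang \cite{Z} and developed by Pasten \cite{P3}. We know the work of Zhang only through \cite{P3}. Pasten's argument uses a congruence $z\equiv1 \bmod Q^q$ in which $\log q$ is large compared with $\log Q/\log\log Q$.

\subsection{The main result}

\begin{theorem}\label{th:main}
Assume \eqref{eq:z}. Let $B\geqslant3$ be a real number such that
\begin{equation}\label{eq:B}
\rmh(z)\leqslant nB\,h_1\cdots h_n .
\end{equation}
Then for every prime number $p$ and every prime ideal $\gp$ above $p$ we have
\[
\ord_\gp(z-1)\leqslant 2^{3n+28D+20}\sqrt{\Delta_K}\;h_1\cdots h_n\,(\log B)\,\log\min\{B,p\}.
\]
\end{theorem}

Condition \eqref{eq:B} holds when $B\geqslant\max_j|b_j|$. The $\alpha_j$ need not be multiplicatively independent, nor units at $\gp$. For fixed $p$ the dependence on $B$ is best possible, as the numbers $z=(1+p)^{p^k}$ show. The factor $\sqrt{\Delta_K}$ does not occur in \eqref{eq:Yu}. It is harmless when $K$ is fixed, but we do not know how to remove it.

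In \S\ref{S:main} we deduce Theorem \ref{th:main} from a height inequality (Proposition \ref{prop:tool}) and from the box principle. The applications are stated in \S\ref{S:appl}. The height inequality is proved in \S\ref{S:det}, and the applications in \S\ref{S:few} and \S\ref{S:abc}.

Several of the ideas have earlier sources. Approximating the fractional powers of $z$ by elements of the group generated by the $\alpha_j$ goes back to Bombieri \cite{Bo} and to Bombieri and Cohen \cite{BC}. From \cite{P3}, which builds on \cite{Z}, we take two ideas: correcting these elements by integers slightly smaller than the modulus, and using monomials in many variables whose exponents lie in a thin slab. In particular Lemma \ref{lem:box} adapts \cite[\S5.2]{P3}. Interpolation determinants are due to Laurent \cite{Lau}. The use of many points and of binomial polynomials comes from the methods of Gel'fond, Baker and Fel'dman. Semistability served as a zero estimate in the work of Faltings and W\"ustholz \cite{FaW}, and our determinant was suggested by the arithmetic Bogomolov inequality \cite{Mo}.

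The new part is Proposition \ref{prop:tool}. With $m$ auxiliary variables, the height inequality of \cite[Lemma 3.1]{P3} has an error term $O(m2^m)$. Our determinant involves $S$ points and replaces this term by $O(1+(\log m)/S)$. This allows $m$ to be as large as $B$.

\section{Proof of Theorem \ref{th:main}}\label{S:main}

\subsection{Diophantine tool}

\begin{definition}
Let $z\in K^\times$ and let $I,E,t$ be positive integers. An {\em auxiliary system} of size $I$, denominator $E$ and level $t$ consists of distinct numbers $\theta_1,\dots,\theta_I$ in $\{0,1/E,\dots,(E-1)/E\}$ and of elements $W_1,\dots,W_I$ of $K^\times$ with $\ord_\gp(W_i-1)\geqslant t$. Its {\em height} with respect to $z$ is
\[
H:=\sum_v\frac{D_v}{D}\log H_v,\qquad\text{where}\quad
H_v:=\max_{1\leqslant i\leqslant I}|W_i|_v\,|z|_v^{-\theta_i}.
\]
\end{definition}

The $W_i$ need not be distinct, and $\ord_\gp0=+\infty$. To the level $t$ we attach the number
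\[
\lambda:=\frac tD\log \rmN\gp .
\]
If the $W_i$ are not all equal, Liouville's inequality shows that the height of the point $(W_1:\cdots:W_I)$ is at least $\lambda-\log 2$. The next statement gives nearly the same lower bound for $H$, when $z$ is close enough to $1$.

\begin{proposition}\label{prop:tool}
Let $z\in K^\times$ not be a root of unity. Consider an auxiliary system of size $I$, denominator $E$, level $t$ and height $H$. Let $q\geqslant1$, $J\geqslant1$ and $S\geqslant2$ be integers such that
\begin{equation}\label{eq:cond}
S\leqslant q,\qquad S\leqslant IJ,\qquad 2J\leqslant S+1,\qquad E\,S(S+1)\leqslant 2qIJ .
\end{equation}
If $\ord_\gp(z-1)\geqslant qt$, then
\begin{equation}\label{eq:tool}
\lambda\leqslant H+\frac{\rmh(z)}E+3+\frac{3(J-1)\lambda+6\log(IJ)+9}{S-1}\cdotp
\end{equation}
\end{proposition}

\subsection{Auxiliary systems of small height}

With the notation \eqref{eq:z}, put
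\[
\Omega_0:=4n\,(2\rme)^n\,(2\rme^{18})^D\sqrt{\Delta_K}\;h_1\cdots h_n .
\]
This number does not depend on $\gp$.

\begin{lemma}\label{lem:box}
Assume $\ord_\gp z=0$. Let $I,E,t$ be positive integers with $E\geqslant I\Omega_0$ and $\lambda\geqslant19+n/D$. Then there is an auxiliary system of size $I$, denominator $E$ and level $t$ whose height satisfies $H\leqslant\lambda-18$.
\end{lemma}

\begin{proof}
For $\theta\in\{0,1/E,\dots,(E-1)/E\}$ put $w_\theta=\prod_j\alpha_j^{\lfloor\theta b_j\rfloor}$. With braces denoting fractional parts, we have
\[
|w_\theta|_v\,|z|_v^{-\theta}=\prod_j|\alpha_j|_v^{-\{\theta b_j\}},\qquad
\ord_\gp w_\theta=-\sum_j\{\theta b_j\}\ord_\gp\alpha_j .
\]
Cut the $j$--th side of the cube $[0,1)^n$ into $\lceil h_j\rceil\leqslant2h_j$ equal intervals. When the point $(\{\theta b_j\})_j$ stays in one of the resulting boxes, \eqref{eq:Liouville} shows that the integer $\ord_\gp w_\theta$ stays in an interval of length $n/\log2$. It therefore takes at most $2n$ values. Hence there is a set $\Theta$ of values of $\theta$, with
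\[
\sharp\Theta\geqslant\frac{E}{2n\,2^nh_1\cdots h_n},
\]
on which both the box and $\ord_\gp w_\theta$ are constant. Let $(\beta_j)_j$ be the upper corner of this box. For $\theta\in\Theta$ we have $0\leqslant\beta_j-\{\theta b_j\}\leqslant1/h_j$, so that
\begin{equation}\label{eq:wtheta}
|w_\theta|_v\,|z|_v^{-\theta}\leqslant\prod_j|\alpha_j|_v^{-\beta_j}\max\{1,|\alpha_j|_v\}^{1/h_j}
\qquad\text{for all }v.
\end{equation}

Put $Y=\frac12\exp(\lambda-18-n/D)$, which is $>1$. In $K\otimes\R$, the set where all archimedean absolute values are $\leqslant Y/2$ has volume at least $Y^D/\sqrt{\Delta_K}$ times the covolume of $\calO_K$. By averaging, one of its translates contains at least $Y^D/\sqrt{\Delta_K}$ points of $\calO_K$. Subtracting one of these points from all of them, we get as many integers $\rho$ whose conjugates are bounded by $Y$. Replace $\rho$ by $\rho+1$ whenever $\rho\in\gp$. This gives a set $\calB\subset\calO_K\smallsetminus\gp$ of integers with conjugates bounded by $2Y$, and
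\[
\sharp\calB\geqslant\frac{Y^D}{2\sqrt{\Delta_K}}=\frac{(\rmN\gp)^t}{2\rme^n(2\rme^{18})^D\sqrt{\Delta_K}}\cdotp
\]
The elements of $\calB$ are distinct modulo $\gp^t$, because the norm of a difference is at most $(4Y)^D<(\rmN\gp)^t$ in absolute value.

Fix $\theta'\in\Theta$. For $(\theta,\rho)\in\Theta\times\calB$, the number $\rho w_\theta/w_{\theta'}$ is a unit at $\gp$. Some class modulo $\gp^t$ is obtained from at least
\[
\sharp\Theta\cdot\sharp\calB\,/\,(\rmN\gp)^t\geqslant E/\Omega_0\geqslant I
\]
pairs. Choose $I$ such pairs $(\theta_i,\rho_i)$. The $\theta_i$ are distinct, since $\theta$ and the class determine $\rho$. The numbers $W_i=\rho_iw_{\theta_i}/(\rho_1w_{\theta_1})$ satisfy $\ord_\gp(W_i-1)\geqslant t$. Finally \eqref{eq:wtheta} and the product formula give
\[
H\leqslant\log(2Y)+\sum_j\frac{\rmh(\alpha_j)}{h_j}\leqslant\log(2Y)+\frac nD=\lambda-18.\qedhere
\]
\end{proof}

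\subsection{Proof of Theorem \ref{th:main}}

We may assume $\ord_\gp(z-1)>0$, so that $\ord_\gp z=0$. If $z$ is a root of unity, then the algebraic integer $z-1$ has norm at most $2^D$ in absolute value, hence $\ord_\gp(z-1)\leqslant D$ and we are done. Otherwise let $t$ be the least positive integer for which $\lambda\geqslant19+n/D$, and put
\[
\Omega=\lceil\Omega_0\rceil,\qquad I=\lceil B\rceil,\qquad E=I\Omega,\qquad S=1+\lceil\log I\rceil,
\]
\[
J=1+\Bigl\lfloor\frac{S-1}\lambda\Bigr\rfloor,\qquad
q=\Bigl\lceil\frac{\Omega S(S+1)}{2J}\Bigr\rceil .
\]
We have $3\leqslant S\leqslant I$ and $2J\leqslant S+1$, hence $q\geqslant\Omega S$. So the conditions \eqref{eq:cond} hold. Take the auxiliary system given by Lemma \ref{lem:box}.

Suppose that $\ord_\gp(z-1)\geqslant qt$. By \eqref{eq:B} we have $\rmh(z)\leqslant E$. We also have $\log I\leqslant S-1$ and $\log J\leqslant J-1\leqslant(S-1)/\lambda$. Proposition \ref{prop:tool} then gives
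\[
\lambda\leqslant(\lambda-18)+1+3+3+6+\frac6{19}+\frac92<\lambda,
\]
which is absurd. Therefore $\ord_\gp(z-1)<qt$.

It remains to bound $qt$. The minimality of $t$ implies
\[
t\leqslant1+\frac{19D+n}{\log2}\leqslant30nD,\qquad
\lambda\leqslant19+n+\log p\leqslant30n\log p .
\]
From $S(S+1)\leqslant3(S-1)^2$, $S-1\leqslant3\log B$ and $J\geqslant\max\{1,(S-1)/\lambda\}$ we get
\[
q\leqslant\frac{\Omega S(S+1)}J\leqslant 6\Omega_0(S-1)\min\{S-1,\lambda\}
\leqslant540\,n\,\Omega_0(\log B)\log\min\{B,p\}.
\]
Since $n^3(2\rme)^n\leqslant24\cdot8^n$, $2\rme^{18}<2^{27}$ and $D\leqslant2^{D-1}$, we have
\[
30nD\cdot540n\cdot4n(2\rme)^n(2\rme^{18})^D\leqslant2^{3n+28D+20}.
\]
Theorem \ref{th:main} follows. \qed

\section{Applications to the values of binary forms}\label{S:appl}

\subsection{Earlier results}

\begin{itemize}
\item For a fewnomial \eqref{eq:F} of degree $d=kr$ with fixed coefficients, the lower bound for $\rad F(x,y)$ obtained by summing \eqref{eq:Yu} over the primes is a power of $d$.

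\item Stewart \cite{S2} proved, for fixed $a>b>0$ and for large $p$ and $n$, that
\[
\ord_p(a^{p-1}-b^{p-1})<p^{1-1/(52\log\log p)}\log a,\qquad
P(a^n-b^n)>n^{1+1/(104\log\log n)}.
\]
This settled a conjecture of Erd\H os. The recent preprint \cite{X} reaches $P(a^n-b^n)>n^{3/2-\epsilon}$ for almost all $n$. Murty and Wong \cite{MW} obtained $n^{2-\epsilon}$ for all large $n$, assuming the $abc$ conjecture. Stewart \cite{S1} has conjectured that $P(\Phi_n(a,b))\gg\varphi(n)^2$, where $\Phi_n$ is the cyclotomic form of index $n$.

\item Let $a+b=c$ with $a,b,c$ coprime and positive, and let $R=\rad(abc)$. We leave aside the disputed approach through inter--universal Teichm\"uller theory. Stewart and Yu \cite{SY} proved $\log c\ll R^{1/3}(\log R)^3$. Zhang \cite{Z} proposed a proof of $\log\log c=o(\log R)$, and Pasten \cite{P3} obtained $\log\log c\ll\log R/\log\log R$. The bound in Theorem \ref{th:abc} (b) below was known with an extra factor $\min\{P(a),P(b),P(c)\}$, and also with an extra factor $1/\eta$ when $a\leqslant c^{1-\eta}$ (Pasten \cite{P2}).
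\end{itemize}

\subsection{New results}

\subsubsection{Fewnomials}

As in \cite{FW}, we assume that the coefficients in \eqref{eq:F} are integers, that $a_0a_r\neq0$, that $a_0T^r+\cdots+a_r$ has no multiple root, and that $d=kr\geqslant3$. We put $\calA=\max\{2,|a_0|,\dots,|a_r|\}$.

\begin{theorem}\label{th:few}
For every $r\geqslant1$ there is an effective constant $C_r$ with the following property. Let $x,y$ be coprime integers with $\calX:=\max\{|x|,|y|\}\geqslant2$ and $F(x,y)\neq0$.

\noindent{\rm(a)} For every prime $p$,
\[
\ord_pF(x,y)\leqslant C_r\,\calA^{r-1}(\log\calA)(\log\calX)(\log d)\log\min\{d,p\}.
\]
{\rm(b)} If $\calA\leqslant\exp(\eta d/\log d)$ with $\eta=(2^{80}3^{15}r^{4r})^{-1}$, then
\[
\log\rad F(x,y)\geqslant\frac{d}{2C_r\,\calA^{r-1}(\log\calA)(\log d)^2}\cdotp
\]
\end{theorem}

For fixed coefficients, the radical is thus at least $\exp(d^{1-o(1)})$, uniformly in $x$ and $y$. The theorem does not give such a bound for trinomials whose middle exponent is arbitrary.

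\subsubsection{Cyclotomic forms and Fermat quotients}

\begin{theorem}\label{th:cyc}
Let $n\geqslant3$ and let $x,y$ be coprime integers with $\calX=\max\{|x|,|y|\}\geqslant2$.

\noindent{\rm(a)} For every prime $p$,
\[
\ord_p(x^n-y^n)\leqslant2^{52}(\log\calX)(\log n)\log\min\{n,p\}.
\]
Moreover $\ord_p(x^{p-1}-y^{p-1})\leqslant2^{52}(\log\calX)(\log p)^2$ for every odd prime $p$.

\noindent{\rm(b)} There is an effective absolute constant $c_0>0$ such that
\[
\log\rad\Phi_n(x,y)\geqslant2^{-53}\frac{\varphi(n)}{(\log n)^2}
\qquad\text{and}\qquad
P\bigl(\Phi_n(x,y)\bigr)\geqslant c_0\frac{\varphi(n)^2}{(\log n)^2}\cdotp
\]
\end{theorem}

In particular the bound $P(a^n-b^n)>n^{2-\epsilon}$ of Murty and Wong holds unconditionally, for all $n$ beyond a number depending only on $\epsilon$.

\subsubsection{The form $XY(X+Y)$}

\begin{theorem}\label{th:abc}
There is an absolute constant $C$ such that, for all coprime positive integers $a,b,c$ with $a+b=c>2$ and $R=\rad(abc)$, we have
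\begin{align*}
{\rm(a)}\qquad&\log c\leqslant(\log\log R)^2\prod_{p\mid abc}(C\log p),\\
{\rm(b)}\qquad&\log c\leqslant\exp\bigl(C\sqrt{\log R\,\log\log R}\,\bigr).
\end{align*}
\end{theorem}

The $abc$ conjecture bounds $\log c$ in terms of the sum of the numbers $\log p$, and (a) bounds it in terms of their product. When $abc$ has a bounded number of prime factors, $\log c$ is therefore at most a power of $\log R$.

\section{An interpolation determinant}\label{S:det}

This section is devoted to Proposition \ref{prop:tool}, whose hypotheses are now in force. We fix an embedding of $K$ into $\C$.

\subsection{Preparation of the proof of Proposition \ref{prop:tool}}

Put $m=IJ$. Number the pairs $(i,j)$, with $1\leqslant i\leqslant I$ and $0\leqslant j<J$, by an index $c\in\{0,\dots,m-1\}$. When $c$ corresponds to $(i,j)$, we put $\vartheta_c=\theta_i$, and the same variable is denoted by $X_c$ or by $X_{i,j}$. For $0\leqslant s<S$ define
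\[
\ell_s=\sum_{i,j}\binom sjW_i^{\,s}X_{i,j},\qquad \varepsilon_s=\frac{S-s}q\cdotp
\]
The linear forms $\ell_s$ are nonzero. Put
\[
\sigma=\sum_s\varepsilon_s=\frac{S(S+1)}{2q},\qquad
\tau=\sum_ss\,\varepsilon_s=\frac{S-1}3\,\sigma .
\]
The conditions \eqref{eq:cond} give
\begin{equation}\label{eq:cond2}
S\leqslant m,\qquad \varepsilon_s\leqslant\min\Bigl\{1,\frac\sigma J\Bigr\},\qquad
\sigma\leqslant\frac{S+1}2,\qquad \frac\sigma m\leqslant\frac1E\cdotp
\end{equation}

Let $T$ be an integer which tends to infinity while all the other data remain fixed. Implied constants in this section may depend on these data. The letters $y,\kappa,\mu,\nu$ denote elements of $\Z_{\geqslant0}^m$, and $|y|$ is the sum of the coordinates of $y$. We always have $|y|=|\kappa|=|\mu|=T$. The symbol $[X^y]$ extracts the coefficient of the monomial $X^y$. Put
\[
N=\binom{T+m-1}{m-1},\qquad V=\frac{NT^2}{m(m+1)},\qquad L=\Bigl\lfloor\frac{\sigma T}m\Bigr\rfloor+1 .
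\]
There are $N$ multi--indices $\kappa$. For $c\neq c'$ we have
\begin{equation}\label{eq:moments}
\sum_\kappa\kappa_c=\frac{NT}m,\qquad
\sum_\kappa\kappa_c\kappa_{c'}=V+O(NT),\qquad
\sum_\kappa\kappa_c^2=2V+O(NT).
\end{equation}
The first formula holds by symmetry. The other two hold because $\sum\kappa_c\kappa_{c'}$ and $\sum\binom{\kappa_c}2$ are both equal to the coefficient of $U^T$ in $U^2(1-U)^{-m-2}$, which is $NT(T-1)/(m(m+1))$.

Let $Z_0,\dots,Z_{S-1}$ be indeterminates, and let $\Lambda_s=\sum_c\Lambda_{s,c}X_c$ $(0\leqslant s<S)$ be linear forms with indeterminate coefficients. We define a matrix $\calM$.
\begin{itemize}
\item Its {\em columns} are indexed by the pairs $(x,y)$ with $x\in\Z$ and
\[
T\leqslant x+\vartheta\cdot y<T+L .
\]
For each $y$ there are $L$ values of $x$, and they lie in $[0,2T]$.
\item Its {\em rows} are indexed by the triples $(s,a,\nu)$ with $0\leqslant s<S$, $0\leqslant a<\lfloor\varepsilon_sT\rfloor$ and $|\nu|=T-k$, where
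\[
k=k(s,a):=\lceil(a+1)/\varepsilon_s\rceil .
\]
\item Its {\em entries} are
\begin{equation}\label{eq:entry}
\binom xaZ_s^{x-a}\;[X^y]\bigl(\Lambda_s^kX^\nu\bigr).
\end{equation}
\end{itemize}

The rows admit a second description. Let $\kappa$ be obtained from $\nu$ by adding $k$ to the coordinate of index $s$. This makes sense because $S\leqslant m$. The condition $\kappa_s\geqslant k(s,a)$ is equivalent to $a<\lfloor\varepsilon_s\kappa_s\rfloor$. So the rows correspond bijectively to the triples
\begin{equation}\label{eq:rows}
(\kappa,s,a)\qquad\text{with}\qquad0\leqslant a<n_s(\kappa):=\lfloor\varepsilon_s\kappa_s\rfloor .
\end{equation}
Let $R_s$ be the number of rows with a given $s$, and let $A_s$ be the sum of $k$ over these rows. For $s\neq s'$ put $M_{ss'}=\sum_\kappa n_s(\kappa)n_{s'}(\kappa)$. The sum of $k(s,a)$ over $a<n_s(\kappa)$ is $\varepsilon_s\kappa_s^2/2+O(T)$. Hence \eqref{eq:moments} yields
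\begin{equation}\label{eq:RAM}
R_s=\varepsilon_s\frac{NT}m+O(N),\qquad A_s=\varepsilon_sV+O(NT),\qquad
M_{ss'}=\varepsilon_s\varepsilon_{s'}V+O(NT).
\end{equation}

The proof has three steps. We find a maximal minor of $\calM$ which does not vanish at $Z_s=z^s$, $\Lambda_s=\ell_s$. We divide it by a product of differences $Z_{s'}-Z_s$ and show that the quotient is small at $\gp$. Finally we show that this division removes almost all the dependence on $\rmh(z)$. The last point rests on the fact that $1/m^2$ and $1/(m(m+1))$ are nearly equal.

\subsection{The zero estimate}

The {\em slope} of a vector bundle on a smooth projective complex curve is its degree divided by its rank. The bundle is {\em semistable} if no nonzero subsheaf has a larger slope. We use two classical facts, for which we refer to \cite[\S6.4]{Laz}.
\begin{itemize}
\item Among the subbundles of maximal slope, there is a unique one of maximal rank.
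\item The dual and the symmetric powers of a semistable bundle are semistable.
\end{itemize}
We also use Grothendieck's theorem that every vector bundle on $\mathbb P^1$ is a direct sum of line bundles.

The numbers $z^s$ are distinct and nonzero. Let $\calF$ be the field generated over $\C(Z)$ by $\zeta=Z^{1/E}$ and by the $(Z-z^s)^{1/q}$, $0\leqslant s<S$. It is Galois over $\C(Z)$. Let $\Gamma$ be its group, $g$ its degree, and $\mathcal C$ the smooth projective curve with function field $\calF$. The functions $Z^{\vartheta_c}$ and $(Z-z^s)^{\varepsilon_s}$ belong to $\calF$.

Inside the space of linear forms in the $X_c$ with coefficients in $\calF$, consider the trivial bundle
\[
\calE_0=\bigoplus_c\calO_{\mathcal C}\,Y_c,\qquad Y_c:=Z^{\vartheta_c}X_c .
\]
Let $\calE\supset\calE_0$ be the bundle whose stalk at a point $P$ above $z^s$ is
\[
\calE_{0,P}+\calO_P\,(Z-z^s)^{-\varepsilon_s}\ell_s,
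\]
and which coincides with $\calE_0$ elsewhere. At such a point $\ell_s$ is part of a basis of $\calE_{0,P}$. Since the orders $\ord_P(Z-z^s)$ add up to $g$, we have $\deg\calE=g\sigma$. The group $\Gamma$, acting on the coefficients of the $X_c$, preserves $\calE_0$ and $\calE$.

\begin{lemma}\label{lem:ss}
The bundle $\calE$ is semistable.
\end{lemma}

\begin{proof}
We work with the duals. The local sections of $\calE_0^\vee$ are the vectors $u\in\calF^m$ for which all $Z^{\vartheta_c}u_c$ are regular. Those of $\calE^\vee$ satisfy in addition
\[
\ord_P\ell_s(u)\geqslant\varepsilon_s\ord_P(Z-z^s)\qquad\text{for $P$ above $z^s$.}
\]
Let $\calG$ be the largest subbundle of maximal slope of $\calE^\vee$. Let $\varrho$ be its rank and let $G\subset\calF^m$ be its generic fibre. We have to prove that $\deg\calG\leqslant-g\sigma\varrho/m$. By uniqueness $G$ is stable under $\Gamma$. By Galois descent it has a basis in $\C(Z)^m$.

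Let $\calG_0\supset\calG$ be the subbundle of $\calE_0^\vee$ with generic fibre $G$. It is the pull--back, under a map of degree $g/E$, of a subbundle $\calG_1$ of the corresponding trivial bundle on the $\zeta$--line. The bundle $\calG_1$ is a sum of line bundles of degrees $\leqslant0$. If $\varrho_0$ of them have degree $0$, then
\begin{equation}\label{eq:G0}
\deg\calG_0\leqslant-\frac gE(\varrho-\varrho_0)\leqslant-\frac{g\sigma}m(\varrho-\varrho_0).
\end{equation}
This is enough when $\varrho_0=0$, so we assume $\varrho_0\geqslant1$.

The global sections of $\calG_1$ form a space of dimension $\varrho_0$. They are the vectors of $G$ of the shape $(Z^{-\vartheta_c}u_c)_c$ with $u_c\in\C$. This space is stable under the substitution $\zeta\mapsto\exp(2\pi\sqrt{-1}/E)\zeta$, which multiplies the coordinate of index $(i,j)$ by $\exp(-2\pi\sqrt{-1}\,\theta_i)$. These $I$ eigenvalues are distinct, so the space is the direct sum of its components in the $I$ blocks of coordinates. Consequently, for some $i$, the space $G_i$ of vectors of $G\cap\C^m$ supported on the $i$--th block has dimension $\varrho_1\geqslant\varrho_0/I$.

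For $u\in G_i$ we have $\ell_s(u)=W_i^{\,s}\sum_ju_{i,j}\binom sj$. As polynomials in $s$, the sums on the right have degree $<J$ and fill a space of dimension $\varrho_1\geqslant1$. They have therefore at most $J-\varrho_1$ common zeroes. If $s$ is not a common zero and if $P$ lies above $z^s$, then $\ell_s$ maps $\calG_{0,P}$ onto $\calO_P$. In that case $\calG_{0,P}/\calG_P$ has length $\varepsilon_s\ord_P(Z-z^s)$. Using $\varepsilon_s\leqslant\sigma/J$ we obtain
\[
\deg\calG_0-\deg\calG\geqslant g\Bigl(\sigma-(J-\varrho_1)\frac\sigma J\Bigr)=\frac{g\sigma\varrho_1}J\geqslant\frac{g\sigma\varrho_0}m\cdotp
\]
Together with \eqref{eq:G0}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:rank}
At the point $Z_s=z^s$, $\Lambda_s=\ell_s$, the rows of $\calM$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that there is a nontrivial relation, with complex coefficients $\beta_{s,a,\nu}$. Put
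\[
\Phi=\sum_{s,a,\nu}\beta_{s,a,\nu}\frac{\ell_s^{k}X^\nu}{(Z-z^s)^{a+1}}=\sum_y\Phi_y(Z)X^y .
\]
By the uniqueness of partial fractions, $\Phi$ has a pole at one of the $z^s$. In the expansion of $\Phi_y$ at infinity, the coefficient of $Z^{-x-1}$ is
\[
\sum_{s,a,\nu}\beta_{s,a,\nu}\binom xaz^{s(x-a)}[X^y](\ell_s^kX^\nu).
\]
By assumption it vanishes for $x_y\leqslant x<x_y+L$, where $x_y=\lceil T-\vartheta\cdot y\rceil$. Let $\widetilde\Phi_y$ be obtained from $\Phi_y$ by subtracting the terms of this expansion with $0\leqslant x<x_y$. Then $\widetilde\Phi_y$ has order $\geqslant-x_y$ at $0$ and order $\geqslant x_y+L+1$ at infinity. At the other points it has the same polar parts as $\Phi_y$. Consider
\[
\widetilde\Phi=Z^{T+1}\sum_y\widetilde\Phi_yX^y=\sum_yZ^{T+1-\vartheta\cdot y}\,\widetilde\Phi_y\,Y^y\neq0 .
\]
The coefficient of $Y^y$ is regular above $0$, and above infinity it vanishes at least as much as $Z^{-L}$. Above $z^s$, the term $\ell_s^kX^\nu(Z-z^s)^{-a-1}$ is a local section of $\Sym^T\calE$, because $a+1\leqslant\varepsilon_sk$.

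Hence $\widetilde\Phi$ is a nonzero global section of $\Sym^T\calE$ which vanishes on a divisor of degree $gL$. It defines a line subbundle of degree $\geqslant gL$. By Lemma \ref{lem:ss}, the bundle $\Sym^T\calE$ is semistable of slope $g\sigma T/m$. This contradicts $L>\sigma T/m$.
\end{proof}

From now on $\Delta\in\Z[Z_s,\Lambda_{s,c}]$ is a minor of $\calM$ which involves all the rows and does not vanish at the point $Z_s=z^s$, $\Lambda_s=\ell_s$. It is homogeneous of degree $A_s$ in the coefficients of $\Lambda_s$.

\subsection{Divisibility}

\begin{lemma}\label{lem:div}
{\rm(a)} There is a polynomial $\Psi\in\Z[Z_s,\Lambda_{s,c}]$ such that
\[
\Delta=\Pi\,\Psi,\qquad\text{where}\quad\Pi=\prod_{s<s'}(Z_{s'}-Z_s)^{M_{ss'}}.
\]
{\rm(b)} Let $U,w_0,\dots,w_{S-1}$ be indeterminates, and let $f_0,\dots,f_{S-1}$ be linear forms with indeterminate coefficients. After the substitution
\begin{equation}\label{eq:subst}
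Z_s=1+U^qw_s,\qquad\Lambda_s=\sum_{l=0}^s\binom slU^lf_l\qquad(0\leqslant s<S),
\end{equation}
the order of $\Psi$ in $U$ is at least $\tau V-O(NT)$.
\end{lemma}

\begin{proof}
(a) Introduce further linear forms $\Lambda_S,\dots,\Lambda_{m-1}$ with indeterminate coefficients, and let $\delta$ be the determinant of $\Lambda_0,\dots,\Lambda_{m-1}$. For fixed $(s,a)$, replace the monomials $X^\nu$ in \eqref{eq:entry} by $\Lambda^\nu=\prod_c\Lambda_c^{\nu_c}$. The corresponding rows are transformed by a symmetric power of the matrix $(\Lambda_{c,c'})$. The determinant of this transformation is $\delta$ raised to the power $\sum_{|\nu|=T-k}\nu_c$, where $c$ is any fixed index. We choose $c=c(s)\neq s$, so that $\nu_c=\kappa_c$. When this is done for all $(s,a)$, the minor $\Delta$ is multiplied by $\delta^b$, where
\begin{equation}\label{eq:b}
b=\sum_s\sum_\kappa n_s(\kappa)\,\kappa_{c(s)}=\sigma V+O(NT).
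\end{equation}
In the indexing \eqref{eq:rows}, the new entries are $\binom xaZ_s^{x-a}\,[X^y]\Lambda^\kappa$.

Fix $\kappa$ and put $n(\kappa)=\sum_sn_s(\kappa)$. Let $\xi_0,\dots,\xi_{n(\kappa)-1}$ be the list made of $Z_0$ repeated $n_0(\kappa)$ times, then $Z_1$ repeated $n_1(\kappa)$ times, and so on. For a polynomial $Q(Z)$, let $\partial_{\kappa,a}Q$ be its divided difference at $\xi_0,\dots,\xi_a$. Thus $\partial_{\kappa,a}Z^x$ is the sum of all monomials of degree $x-a$ in $\xi_0,\dots,\xi_a$. Newton's interpolation formula reads
\[
Q\equiv\sum_{a<n(\kappa)}(\partial_{\kappa,a}Q)\prod_{l<a}(Z-\xi_l)\quad\bmod\ \prod_s(Z-Z_s)^{n_s(\kappa)}.
\]
It expresses the Taylor coefficients $Q^{(a)}(Z_s)/a!$, $a<n_s(\kappa)$, in terms of the divided differences, by means of a triangular matrix. The diagonal entry attached to $(s,a)$ is $\prod_{s'<s}(Z_s-Z_{s'})^{n_{s'}(\kappa)}$. Taking the product over $\kappa$, we find
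\begin{equation}\label{eq:Xi}
\delta^b\Delta=\pm\Pi\,\Xi .
\end{equation}
Here $\Xi$ is the determinant which has the same columns as $\Delta$, whose rows are indexed by
\[
\calR=\{(\kappa,a):0\leqslant a<n(\kappa)\},
\]
and whose entries are $(\partial_{\kappa,a}Z^x)\,[X^y]\Lambda^\kappa$. It is a polynomial with integer coefficients. The differences $Z_{s'}-Z_s$ are prime elements of the polynomial ring, and they do not divide $\delta$. This proves (a), and \eqref{eq:Xi} becomes $\delta^b\Psi=\pm\Xi$.

\smallskip
(b) Complete \eqref{eq:subst} by $\Lambda_c=f_c$ for $c\geqslant S$, where these $f_c$ also have indeterminate coefficients. Then $\delta$ has order exactly $S(S-1)/2$ in $U$. Put
\[
\langle\mu\rangle=\sum_{s<S}s\mu_s,\qquad
\phi(\mu,l)=ql-\sum_{s<S}(S-s)\mu_s=q\Bigl(l-\sum_{s<S}\varepsilon_s\mu_s\Bigr).
\]
The product $\Lambda^\kappa$ is a combination, with integer coefficients, of the $U^{\langle\mu\rangle}f^\mu$ such that $\sum_{s<S}\mu_s=\sum_{s<S}\kappa_s$. Next, we have
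\[
\partial_{\kappa,a}Z^x=\sum_{l\geqslant a}\binom xl\,\partial_{\kappa,a}(Z-1)^l .
\]
The factor $\partial_{\kappa,a}(Z-1)^l$ is a form of degree $l-a$ in $\xi_0-1,\dots,\xi_a-1$, hence a multiple of $U^{q(l-a)}$. So the row $(\kappa,a)$ of $\Xi$ is a combination of the vectors
\[
{\bf v}_{\mu,l}=\Bigl(\binom xl\,[X^y]f^\mu\Bigr)_{(x,y)},
\]
in which the coefficient of ${\bf v}_{\mu,l}$, when it is not zero, has order in $U$ at least
\[
\langle\mu\rangle+q(l-a)=\langle\kappa\rangle+\phi(\mu,l)-\phi(\kappa,a).
\]
Expand $\Xi$ by multilinearity. A term vanishes unless the pairs $(\mu,l)$ chosen in the different rows are distinct. They then form a set $\calS$ with $\sharp\calS=\sharp\calR$, and the order of the term is at least
\[
\sum_\kappa n(\kappa)\langle\kappa\rangle+\sum_{\calS\smallsetminus\calR}\phi-\sum_{\calR\smallsetminus\calS}\phi .
\]
Since $0\leqslant\sum_s\varepsilon_s\mu_s-n(\mu)<S$, the function $\phi$ is negative on $\calR$ and exceeds $-qS$ outside $\calR$. The last two sums therefore contribute at least $-qS\,\sharp\calR=-O(NT)$. By \eqref{eq:moments}, the first sum is
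\[
\sum_{s,s'}\varepsilon_s\,s'\sum_\kappa\kappa_s\kappa_{s'}+O(NT)=\Bigl(\sigma\frac{S(S-1)}2+\tau\Bigr)V+O(NT).
\]
We subtract the order $bS(S-1)/2$ of $\delta^b$ and use \eqref{eq:b}. This proves (b).
\end{proof}

Let $\psi\in K^\times$ be the value of $\Psi$ at $Z_s=z^s$, $\Lambda_s=\ell_s$.

\begin{lemma}\label{lem:padic}
We have $\ord_\gp\psi\geqslant t\bigl(\tau-(J-1)\sigma\bigr)V-O(NT)$.
\end{lemma}

\begin{proof}
Choose $\varpi\in K$ with $\ord_\gp\varpi=t$. The numbers $w_s=(z^s-1)/\varpi^q$ are integral at $\gp$. So are the coefficients of the linear forms
\[
f_l=\varpi^{J-1-l}\sum_i\ \sum_{j\leqslant\min\{l,J-1\}}\binom ljW_i^{\,j}(W_i-1)^{l-j}X_{i,j}.
\]
The identity $\sum_{l\geqslant j}\binom sl\binom ljW^j(W-1)^{l-j}=\binom sjW^s$ shows that
\[
\varpi^{J-1}\ell_s=\sum_{l=0}^s\binom sl\varpi^lf_l .
\]
We apply Lemma \ref{lem:div} (b) with $U=\varpi$. By homogeneity, the corresponding value of $\Psi$ is $\varpi^{(J-1)\sum_sA_s}\psi$. Its order at $\gp$ is at least $t\tau V-O(NT)$, and \eqref{eq:RAM} completes the proof.
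\end{proof}

\subsection{Width and length}

Let $\Delta_1,\Pi_1,\Psi_1\in\Z[Z,\Lambda_{s,c}]$ be obtained from $\Delta,\Pi,\Psi$ by putting $Z_s=Z^s$. These polynomials are nonzero. Give the weight $1$ to $Z$ and the weight $s\vartheta_c$ to $\Lambda_{s,c}$. The {\em width} of a nonzero polynomial is the difference between the largest and the smallest weights of its monomials. The width of a product is the sum of the widths. The {\em length} $\Vert\cdot\Vert$ is the sum of the absolute values of the coefficients.

\begin{lemma}\label{lem:width}
The width $w$ of $\Psi_1$ satisfies $w\leqslant\tau V/E+O(NT)$.
\end{lemma}

\begin{proof}
To the column $(x,y)$ attach the number $\tilde x=x+\vartheta\cdot y-T\in[0,L)$. A nonzero entry \eqref{eq:entry} is a monomial of weight
\[
s(x-a)+s\,\vartheta\cdot(y-\nu)=s\tilde x+s(T-a-\vartheta\cdot\nu).
\]
The last term depends only on the row. So, up to an additive constant, the weight of a term in the expansion of $\Delta_1$ is $\Sigma_1+\cdots+\Sigma_{S-1}$, where $\Sigma_l$ is the sum of $\tilde x$ over the columns matched with rows having $s\geqslant l$.

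The number of these columns is $\varrho=\sum_{s\geqslant l}R_s$. Each of the intervals $[0,1),\dots,[L-1,L)$ contains $\tilde x$ for exactly $N$ columns of $\calM$. Hence
\[
\frac{\varrho^2}{2N}-\varrho\leqslant\Sigma_l\leqslant\varrho L-\frac{\varrho^2}{2N}+\varrho .
\]
By \eqref{eq:RAM}, the difference between these bounds is
\[
\varrho\Bigl(L-\frac\varrho N+2\Bigr)=\frac{NT^2}{m^2}\Bigl(\sum_{s\geqslant l}\varepsilon_s\Bigr)\Bigl(\sum_{s<l}\varepsilon_s\Bigr)+O(NT).
\]
Put $\gamma=\sum_{s<s'}(s'-s)\varepsilon_s\varepsilon_{s'}$. Summing over $l$, we see that the width of $\Delta_1$ is at most
\[
\gamma\frac{NT^2}{m^2}+O(NT)=\gamma\Bigl(1+\frac1m\Bigr)V+O(NT).
\]
The width of $\Pi_1$ is exactly $\sum_{s<s'}(s'-s)M_{ss'}=\gamma V+O(NT)$. Therefore $w\leqslant\gamma V/m+O(NT)$. Finally $\gamma\leqslant\sigma\tau$, and $\sigma/m\leqslant1/E$ by \eqref{eq:cond2}.
\end{proof}

\begin{lemma}\label{lem:length}
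We have $\log\Vert\Psi_1\Vert\leqslant\bigl((2\log m+3)\sigma+\frac{13}4\tau\log2\bigr)V+o(V)$.
\end{lemma}

\begin{proof}
Since $a<k$ and $x\leqslant2T$, we have $\binom xa\leqslant m^a(1+1/m)^x\leqslant m^k\rme^{2T/m}$. So the entry \eqref{eq:entry} has length at most $m^{2k}\rme^{2T/m}$. The determinant has $O(NT)$ rows, hence $\exp(O(NT\log T))$ terms. By \eqref{eq:RAM} and $m\geqslant2$,
\[
\log\Vert\Delta_1\Vert\leqslant2(\log m)\sum_sA_s+\frac{2T}m\sum_sR_s+o(V)\leqslant(2\log m+3)\sigma V+o(V).
\]

Fix a monomial in the $\Lambda_{s,c}$ which occurs in $\Psi_1$. Up to sign and to powers of $Z$, its coefficients in $\Psi_1$ and in $\Delta_1$ are polynomials $Q_1(Z)$ and $Q_2(Z)$ with nonzero constant terms. They satisfy $\deg Q_1\leqslant w$ and
\[
Q_1=Q_2\prod_{s<s'}(1-Z^{s'-s})^{-M_{ss'}}\qquad\text{in }\Z[[Z]].
\]
Put $M=\sum_{s<s'}M_{ss'}$. A coefficient of index $\leqslant w$ of the last product is at most the number of $M$--tuples of nonnegative integers with sum $\leqslant w$, hence at most $2^{M+w}$. So every coefficient of $\Psi_1$ is bounded by $2^{M+w}\Vert\Delta_1\Vert$. By \eqref{eq:RAM} and \eqref{eq:cond2},
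\[
M\leqslant\frac{\sigma^2}2V+o(V)\leqslant\frac{S+1}4\cdot\frac{3\tau}{S-1}V+o(V)\leqslant\frac94\tau V+o(V),
\]
and $w\leqslant\tau V+o(V)$ by Lemma \ref{lem:width}. The number of variables is fixed and the degree of $\Psi_1$ is $T^{O(1)}$, so $\Psi_1$ has $T^{O(1)}$ monomials. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tool}}

Let $\omega$ be the smallest weight of a monomial of $\Psi_1$, and put
\[
A=\sum_ssA_s=\tau V+O(NT).
\]
Let $\chi_v$ be $1$ if $v$ is archimedean and $0$ otherwise. The coefficient of $X_c$ in $\ell_s$ has absolute value at most $(2^{\chi_v}H_v)^s|z|_v^{s\vartheta_c}$ at $v$. Every monomial of $\Psi_1$ has degree $A_s$ in the coefficients of $\Lambda_s$, and its weight lies in $[\omega,\omega+w]$. Therefore
\[
|\psi|_v\leqslant\Vert\Psi_1\Vert^{\chi_v}\,(2^{\chi_v}H_v)^A\,|z|_v^\omega\,\max\{1,|z|_v\}^w\qquad\text{for all }v.
\]
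At the place $\gp$ the right--hand side is $1$, since $z$ and the $W_i$ are units there. At this place we use Lemma \ref{lem:padic} instead. The product formula, applied to $\psi$ and to $z$, gives
\[
\lambda\bigl(\tau-(J-1)\sigma\bigr)V\leqslant\log\Vert\Psi_1\Vert+A(H+\log2)+w\,\rmh(z)+o(V).
\]
We insert Lemmas \ref{lem:width} and \ref{lem:length}, divide by $\tau V$ and let $T$ tend to infinity. Since $\sigma/\tau=3/(S-1)$, we obtain
\[
\lambda\Bigl(1-\frac{3(J-1)}{S-1}\Bigr)\leqslant H+\frac{\rmh(z)}E+\frac{17}4\log2+\frac{6\log m+9}{S-1}\cdotp
\]
As $\frac{17}4\log2<3$, this implies \eqref{eq:tool}. Proposition \ref{prop:tool}, and with it Theorem \ref{th:main}, is proved. \qed

\section{Proofs of Theorems \ref{th:few} and \ref{th:cyc}}\label{S:few}

In both theorems $x$ and $y$ are coprime with $\calX\geqslant2$. Hence $xy\neq0$, $x/y\neq\pm1$ and $\rmh(x/y)=\log\calX$.

\subsection{Proof of Theorem \ref{th:few}}

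(a) Exchanging the two variables if necessary, we assume $p\nmid y$. Let $f$ run over the primitive irreducible factors of positive degree of $a_0T^r+\cdots+a_r$ in $\Z[T]$, taken up to sign. For each $f$ choose a root $\alpha_f$, and put $K_f=\Q(\alpha_f)$ and $z_f=(x/y)^k\alpha_f^{-1}$. Then
\[
F(x,y)=a_r\,y^d\prod_f\rmN_{K_f/\Q}(1-z_f).
\]
In particular $z_f\neq1$. The residue degrees of the primes above $p$ in the fields $K_f$ add up to at most $r$. Hence
\begin{equation}\label{eq:ordF}
\ord_pF(x,y)\leqslant2\log\calA+r\max_{f,\ \gp\mid p}\max\{0,\ord_\gp(z_f-1)\}.
\end{equation}
Let $D=\deg f\leqslant r$. The Mahler measure of $f$ satisfies $\rmM(f)\leqslant\sqrt{r+1}\,\calA$ and $D\,\rmh(\alpha_f)=\log\rmM(f)$. The discriminant of $f$ is the discriminant of an order of $K_f$ (see \cite{BM}), and its absolute value is at most $D^D\rmM(f)^{2D-2}$ (see \cite{Ma}). So $\sqrt{\Delta_{K_f}}\ll_r\calA^{r-1}$. We apply Theorem \ref{th:main} to $z_f$ with
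\[
n=2,\qquad h_1=2r\log\calX,\qquad h_2=\log(\sqrt{r+1}\,\calA),\qquad B=d .
\]
Together with \eqref{eq:ordF}, this gives (a).

\smallskip
(b) By \cite[Corollary 2.5]{FW} we have
\[
\log|F(x,y)|\geqslant\bigl(d-2^{79}3^{15}r^{4r}(\log d)(\log\calA)\bigr)\log\calX\geqslant\frac d2\log\calX .
\]
On the other hand, $\log|F(x,y)|\leqslant\bigl(\max_p\ord_pF(x,y)\bigr)\log\rad F(x,y)$. So (b) follows from (a). \qed

\subsection{Proof of Theorem \ref{th:cyc}}

(a) A prime which divides $x^n-y^n$ does not divide $y$. We apply Theorem \ref{th:main} over $\Q$ with the single number $\alpha_1=x/y$, with $h_1=2\log\calX$ and with $b_1=B=n$. For the second assertion we take $b_1=p-1$ and $B=p$.

\smallskip
(b) By \cite[Theorem 1.1]{FLW} we have
\[
\Phi_n(x,y)\geqslant(\sqrt3\,\calX/2)^{\varphi(n)}\geqslant\calX^{\varphi(n)/2}.
\]
Since $\Phi_n(x,y)$ divides $x^n-y^n$, the bound for the radical follows from (a).

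Let $P=P(\Phi_n(x,y))$, which is $\geqslant2$. By decreasing $c_0$, we may assume that $n$ exceeds an effective absolute constant. Every prime factor of $\Phi_n(x,y)$ divides $n$ or is congruent to $1$ modulo $n$. Put $P'=\max\{P,n^{3/2}\}$. By the Brun--Titchmarsh inequality \cite{MV}, there are at most $2P'/(\varphi(n)\log(P'/n))$ primes $p\leqslant P'$ with $p\equiv1\bmod n$. As $\log(P'/n)\geqslant\frac13\log P'$, we obtain
\[
2^{-53}\frac{\varphi(n)}{(\log n)^2}\leqslant\log\rad\Phi_n(x,y)\leqslant\log n+\frac{6P'}{\varphi(n)}\cdotp
\]
For large $n$ this gives $P'\geqslant2^{-57}\varphi(n)^2/(\log n)^2>n^{3/2}$, and then $P=P'$. \qed

\section{Proof of Theorem \ref{th:abc}}\label{S:abc}

Since $c>2$, we have $R\geqslant6$. Both assertions come from the following lemma, applied to two different factorizations of $-a/b$.

\begin{lemma}\label{lem:abc}
Write $-a/b=\alpha_1^{b_1}\cdots\alpha_n^{b_n}$ with $\alpha_j\in\Q^\times$ and $b_j\in\Z$. Let $h_j\geqslant\max\{1,\rmh(\alpha_j)\}$, and put $\calH=h_1\cdots h_n$ and $Y=2^{3n+48}\log\rad(c)$. Then
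\[
\log c\leqslant16\,\calH\,Y(\log Y)^2 .
\]
\end{lemma}

\begin{proof}
Put $z=-a/b$ and $B=(\log c)/\calH$. We may assume $B\geqslant3$. Condition \eqref{eq:B} holds because $\rmh(z)\leqslant\log c$. Since $z-1=-c/b$, Theorem \ref{th:main} gives
\[
\log c=\sum_{p\mid c}\ord_p(z-1)\log p\leqslant\calH\,Y(\log B)^2 .
\]
Thus $\log B\leqslant\log Y+2\log\log B\leqslant\log Y+\frac34\log B$. Hence $\log B\leqslant4\log Y$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:abc}]
(a) Take for the $\alpha_j$ the number $-1$, with $h_j=1$, and the primes $p\mid ab$, with $h_j=2\log p$. Then $n$ is at most the number of primes dividing $abc$, and $\log Y\ll n\log\log R$. A sum of numbers $\geqslant2$ does not exceed their product, so $\log\rad(c)\leqslant\prod_{p\mid c}(3\log p)$. Lemma \ref{lem:abc} now gives (a).

\smallskip
(b) We separate the primes according to their exponents, as in \cite{P2}. Pasten \cite[Theorem 16.8]{P1} has proved that
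\[
\prod_{p\mid abc}\ord_p(abc)\ll_\epsilon R^{8/3+\epsilon}\qquad\text{for every }\epsilon>0 .
\]
Put $G=\exp\bigl(\sqrt{\log R\,\log\log R}\,\bigr)$. It follows that the number of primes with $\ord_p(ab)>G$ is $O(\log R/\log G)$. Let $\alpha_2,\dots,\alpha_n$ be these primes, with $h_j=\log R$. Let $\alpha_1$ collect the sign and the remaining prime powers in $-a/b$, with $h_1=G\log R$. Then
\[
n\ll\sqrt{\log R/\log\log R},\qquad
\calH=G(\log R)^n\leqslant G^{O(1)},\qquad
Y\leqslant2^{3n+48}\log R\leqslant G^{O(1)}.
\]
Lemma \ref{lem:abc} gives $\log c\leqslant G^{O(1)}$, which is (b).
\end{proof}

\end{document}
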